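\documentclass{amsart}
\usepackage{amssymb}
\allowdisplaybreaks[4]
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\pa}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\vs}{\varsigma}
\newcommand{\ta}{\tilde a}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\numberwithin{equation}{section}

\title[Screening fluctuations and selection]{On screening fluctuations and the selection principle for Ostwald ripening}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a selection principle for the monopole model of Ostwald ripening, a deterministic system of droplets in three dimensions which interact through a diffusion field. The initial volumes are independent and bounded, with a tail that vanishes like a power $p<4$ at the largest size. Mean field theory predicts convergence to a self-similar profile which depends on $p$. We show that at small volume fraction $\phi$ the droplets follow this profile only until a time of order $\phi^{-p/4}$. They then pass to the smooth profile of Lifshitz and Slyozov, and follow it up to a higher power of $1/\phi$. The transition is caused by Gaussian fluctuations of the screened field, which the droplets themselves generate.
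\end{abstract}

\maketitle

\section{Introduction.}

The theory of Lifshitz, Slyozov and Wagner (LSW) \cite{ls,w} describes a dilute collection of droplets which exchange mass by diffusion. A droplet of volume $x$ and radius $R=x^{1/3}$ feels the others only through a mean field $\theta(t)$, and the density of droplets satisfies
\begin{equation}\label{lsw}
\frac{\pa c}{\pa t}+\frac{\pa}{\pa x}\left[(\theta(t)x^{1/3}-1)c\right]=0,\qquad \int_0^\infty xc(x,t)\,dx=\text{constant}.
\end{equation}
The conservation law forces $1/\theta$ to be the mean radius $\langle R\rangle$. For $\kappa\ge2$ put
\begin{equation}\label{profile}
P_\kappa(v)=\kappa+v-(\kappa+1)v^{1/3},\qquad w_\kappa(v)=\exp\left[-\int_0^v\frac{dv'}{P_\kappa(v')}\right]\quad(0\le v<1),
\end{equation}
and $w_\kappa(v)=0$ for $v\ge1$. Then (\ref{lsw}) has a self-similar solution in which the fraction of droplets larger than $x$ is $w_\kappa(\kappa x/t)$, and $\langle R\rangle^3=\kappa^2t/(\kappa+1)^3$. If $\kappa=2+3/p$ then $w_\kappa$ vanishes like $(1-v)^p$. The profile $w_2$ vanishes to infinite order.

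It was asserted in \cite{ls,w} that ripening leads to $w_2$. This is false for (\ref{lsw}), whose large time behavior is decided by the end of the support of the data \cite{cp,gms,np1}. Conlon and Dabkowski \cite{cd1} proved that regular data with a tail vanishing like a $p$th power converge to $w_{2+3/p}$. Niethammer and Vel\'azquez \cite{nv1} proved a local convergence theorem for $w_2$. The {\it selection problem} is to find an effect, neglected in (\ref{lsw}), which restores the universality of $w_2$.

One candidate is diffusion in the variable $x$ \cite{meer}. For the linear model of Carr and Penrose \cite{cp}, Conlon, Dabkowski and Wu \cite{cdw} proved selection in a semi-classical approximation, and Conlon and Dabkowski \cite{cd2} proved it for the full diffusive equation. In these works the noise is put into the equation. A second candidate needs no added noise. At positive volume fraction a droplet communicates only with the finitely many droplets within a screening length, so the field it sees fluctuates. This mechanism goes back to Marder \cite{marder}, and was developed by formal asymptotics by Niethammer and Vel\'azquez \cite{nv3}; see also \cite{hno}. The rigorous derivations of mean field equations from many droplet systems \cite{gn,n,no,nv2} concern bounded time intervals, on which the fluctuations disappear in the limit. To our knowledge no selection principle has been proved for such a system. We prove one here.

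We use the monopole approximation, on which \cite{hno,marder,nv3} are based. Let $\T$ be the three dimensional torus of side $L$, and $G$ the mean zero solution of $-\Delta G=\delta-L^{-3}$ on $\T$. Droplets sit at sites $j$ of the cubic lattice of spacing $h$ in $\T$. With $R_j=x_j^{1/3}$ the equations are
\begin{equation}\label{mono}
\dot x_j=R_ju_j-1,\qquad u_j=\bar u-h^3\sum_{i\ne j}G(j-i)\dot x_i,\qquad\sum_j\dot x_j=0 .
\end{equation}
The last equation determines $\bar u(t)$, and a droplet is removed when its volume reaches $0$. These equations say that a sum of point sources satisfies the Gibbs--Thomson condition on spheres of radius $h^3R_j/4\pi$. Thus the initial screening length is of order $1$, and the volume fraction is of order
\[
\phi=h^6 .
\]
We start at time $t=1$ with independent identically distributed volumes $a_j\in[0,1]$. The value $0$ may have positive probability, in which case the droplets occupy a random subset of the lattice. We assume that on $(0,1]$ the law has a density, and that for some $p,c_0,C>0$,
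\begin{equation}\label{data}
\text{the density is at most }C(1-a)^{p-1},\qquad \lim_{\delta\to0}\delta^{-p}\,\PP(a_j>1-\delta)=c_0 .
\end{equation}
Let $w(x,t)$ be the fraction of the droplets present at time $t$ which are larger than $x$, and $\langle R\rangle_t$ their mean radius. We measure the distance to a self-similar solution by
\[
\mathcal D_\kappa(t)=\sup_{x\ge0}\left|w(x,t)-w_\kappa(\kappa x/t)\right|+\left|\frac{\langle R\rangle_t^3}{t}-\frac{\kappa^2}{(\kappa+1)^3}\right| .
\]
An event has {\it overwhelming probability} if it fails with probability $O(h^n)$ for every $n$ as $h\to0$.

\begin{theorem}\label{main}
Assume (\ref{data}) with $0<p<4$, and let $h^{-2}\le L\le h^{-A}$ for some fixed $A$. Fix $\gamma$ with
\begin{equation}\label{gamma}
p/4<\gamma<\min\{1,3p/4\}.
\end{equation}
For every $\ve>0$ there is $M$, independent of $h$, such that with overwhelming probability the following holds. The system (\ref{mono}) has a unique solution for $1\le t\le\phi^{-\gamma}$, no two droplets touch, and
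\begin{align}
\mathcal D_{2+3/p}(t)&\le\ve\qquad\text{for }\ M\le t\le M^{-1}\phi^{-p/4},\label{first}\\
\mathcal D_{2}(t)&\le\ve\qquad\text{for }\ M\phi^{-p/4}\le t\le\phi^{-\gamma}.\label{second}
\end{align}
\end{theorem}

For example, if the volumes are uniformly distributed then $p=1$. The ratio $\langle R\rangle_t^3/t$ first settles at $25/216$, where it would stay forever under (\ref{lsw}). Around time $\phi^{-1/4}$ it moves to the Lifshitz--Slyozov value $4/27$. The case $p=1$ is of physical interest, since nucleation is predicted to leave a density with a jump at the largest size \cite{fn}.

Our second theorem identifies the mechanism. On these time scales, the effect of the spatial fluctuations on each droplet is equivalent to a small Gaussian change of its initial volume.

\begin{theorem}\label{mech}
Under the hypotheses of Theorem \ref{main} there are $c>0$, a deterministic function $\theta(\cdot)$, a number $\sigma$ of exact order $\phi^{1/4}$, and identically distributed variables $\zeta_j$ with the following properties. The variable $\zeta_j$ is independent of $a_j$, and $\zeta_j/\sigma$ converges in law to a standard normal variable as $h\to0$. If $X(a,t)$ solves $\pa_tX=\theta X_+^{1/3}-1$ with $X(a,1)=a$, then with overwhelming probability
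\[
\left|x_j(t)-X(a_j+\zeta_j,t)_+\right|\le\phi^c\,t\qquad\text{for all droplets $j$ and }1\le t\le\phi^{-\gamma}.
\]
\end{theorem}

At time $\phi^{-1}$ the radii would be comparable to the lattice spacing, and (\ref{mono}) does not describe collisions. Thus $p<4$ is exactly the range in which the transition time comes earlier. The restriction $\gamma<3p/4$ arises because late survivors cluster at the peaks of $\zeta$, and we need the interaction within a cluster to be weak. We make no claim about later times, or about the full free boundary problem.

In \S2 we obtain bounds for the LSW flow when the edge of the data is smoothed by a Gaussian, uniformly in the variance. In \S3 we show by a monotonicity formula that its scaling limits away from the transition time are self-similar. In \S4 we prove that spatial perturbations grow at essentially the rate of a displacement of the edge, and no faster. This sharp rate allows us in \S5 to compare (\ref{mono}) with an LSW flow over times which are powers of $1/\phi$. In \S6 we apply the comparison twice: first to compute $\zeta$, and then to follow the system through the transition.

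We write $\alpha=1/p$. The letters $c,C$ denote positive constants independent of $h$, and $f\asymp g$ means $cg\le f\le Cg$. We write $f\prec g$, or $f=O_\prec(g)$, if $|f|\le h^{-o(1)}g$, where the $o(1)$ is deterministic and uniform in sites, positions and times.

\section{The LSW Flow with a Gaussian Edge}

Let $\theta$ be positive and piecewise continuous on $[1,t^*]$, and define
\begin{equation}\label{flow}
\pa_tX(a,t)=\theta(t)X(a,t)_+^{1/3}-1,\qquad X(a,1)=a\in\mathbb R .
\end{equation}
We call $a$ a {\it label}. It is {\it alive} at time $t$ if $X(a,t)>0$, that is if $a>a_*(t)$, where $X(a_*(t),t)=0$. On alive labels
\begin{equation}\label{J}
J(a,t)=\pa_aX(a,t)=\exp\left[\frac13\int_1^t\theta(s)X(a,s)^{-2/3}\,ds\right]
\end{equation}
is decreasing in $a$. For $0\le\sigma\le1$ and a standard normal variable $\mathcal N$, put
\[
\hat W(a)=c_0\,\E(1-a+\sigma\mathcal N)_+^p,\qquad \vs(t)=\max\{t^{-\alpha},\sigma\}.
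\]
The {\it level} of $a$ is $\xi=-\log\hat W(a)$. Let $a(\xi)$ be the inverse function and $b_0=-a''/a'$. Then, uniformly in $\sigma$,
\begin{equation}\label{b0}
\begin{gathered}
0\le b_0\le C,\qquad b_0\to\alpha\ \text{ as }\sigma^pe^\xi\to0,\qquad b_0\to0\ \text{ as }\sigma^pe^\xi\to\infty,\\
a'(\log t)\asymp\vs(t)\left[\log(2+\sigma^pt)\right]^{-1/2}.
\end{gathered}
\end{equation}
This is clear for $\sigma=0$. Otherwise $\hat W$ is a rescaling of $\mathcal W(s)=\E(\mathcal N-s)_+^p$, and $b_0=-(\log\mathcal W)''/[(\log\mathcal W)']^2$. The function $\mathcal W$ is a convolution of log-concave functions, so it is log-concave. As $s\to-\infty$ it is asymptotic to $|s|^p$, together with its derivatives. The formula $\mathcal W(s)=(2\pi)^{-1/2}e^{-s^2/2}\int_0^\infty y^pe^{-sy-y^2/2}dy$ gives $-(\log\mathcal W)''\le1$, and $-(\log\mathcal W)'\sim s$ as $s\to\infty$. This proves (\ref{b0}).

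Write $x(\xi,t)=X(a(\xi),t)$ and $q=\pa_\xi x$. Let $\xi_*(t)$ be the level of $a_*(t)$, and call $d=\xi-\xi_*(t)$ the {\it depth}. For $d>0$ we have from (\ref{J}) that
\begin{equation}\label{b1}
-\pa_\xi\log q=b_0+b_1,\qquad b_1(\xi,t)=\frac29\int_1^t\theta x^{-5/3}q\,ds .
\end{equation}
Hence $q$ and $b_1$ are nonincreasing in $\xi$. Put $M_n(t)=\int_{\xi_*}^\infty x^ne^{-\xi}d\xi$. We shall only assume that the LSW constraints hold approximately.

\begin{lem}\label{apriori}
Suppose that
\begin{equation}\label{approx}
M_1\asymp1,\qquad\theta M_{1/3}\asymp M_0\qquad\text{on }[1,t^*].
\end{equation}
Then, with constants independent of $\sigma$ and $t^*$:
\begin{enumerate}
\item[(a)] $e^{\xi_*(t)}\asymp t$ and $\theta(t)\asymp t^{-1/3}$;
\item[(b)] $q\asymp t$ for $0\le d\le1$;
\item[(c)] $b_1\le Cd^{-1/2}$ for $d\ge1$;
\item[(d)] $X(a,s)\ge c\min\{s,\,t-s+X(a,t)\}$ for $s\le t$ and $a\ge a_*(t)$.
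\end{enumerate}
\end{lem}

\begin{proof}
Let $\Lambda=e^{\xi_*}$. By concavity in $\xi$ we have $M_n\asymp\Lambda^{-1}x(\xi_*+1,t)^n$. Hence $x(\xi_*+1,t)\asymp\Lambda$, $\theta\asymp\Lambda^{-1/3}$ and $q(\xi_*,t)\ge c\Lambda$. Let $D=\sup_tq(\xi_*,t)/\Lambda$, so that $\dot\xi_*=1/q(\xi_*,t)\ge1/(D\Lambda)$. We show that $D\le C$.

Since $b_1$ is nonincreasing, (\ref{b1}) gives $q(\xi')\ge q(\xi)b_1(\xi)(\xi-\xi')$ for $\xi_*<\xi'<\xi$. Thus $x\ge qb_1d^2/2$. For $d\ge1$ it follows that
\[
\pa_t(b_1^2)=\tfrac49\,\theta x^{-2/3}\,qb_1/x\le C\Lambda^{-1}d^{-2}\le CD\,\dot\xi_*\,d^{-2},
\]
and so $b_1^2\le CD/d$.

Now fix a level $\xi$ which dies by time $t^*$. From the first time $s_1$ at which its depth is at most $1$ until its death, we have $\Lambda\asymp e^\xi$. Choose $c'$ so that during this period $x\le c'e^\xi$ implies $\pa_tx\le-1/2$. Let $s_2\ge s_1$ be the first time with $x(\xi,s_2)\le c'e^\xi$. Because $\pa_tb_1=\frac23\pa_tq/x$, every level in $[\xi,\xi_*(s_2)+1]$ satisfies at time $s_2$
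\[
-\frac{\pa q}{\pa x}=b_0+b_1\le C\sqrt D+Ce^{-\xi}q .
\]
At depth $1$ we have $q\le x\le Ce^\xi$. Gronwall's inequality in $x$ now gives $q(\xi,s_2)\le C\sqrt D\,e^\xi$. After time $s_2$ the integral in (\ref{J}) increases by at most $C$. Hence $D\le C\sqrt D$.

We conclude that $\dot\Lambda\asymp1$, which proves (a) and (c). If $X(a,s)\le cs$ with $c$ small, then $\pa_tX\le-1/2$ from time $s$ on. This proves (d). For (b) it remains to bound $\log[q(\xi_*(t),\cdot)/q(\xi_*(t)+1,\cdot)]$ at time $t$. By (c) it is bounded at the earlier time when $\xi_*(t)$ had depth $1$, or at time $1$ if there is no such time. By (\ref{J}) and (d) it then increases by at most $C$.
\end{proof}

An {\it eternal solution of index $\beta\ge0$} consists of a continuous $\theta$ on $(0,\infty)$ and solutions $x(\xi,\cdot)$ of the differential equation in (\ref{flow}), increasing and $C^1$ in $\xi\in\mathbb R$, with the following properties. The mass $M_1$ is constant, the bounds (a)--(d) hold, and (\ref{b1}) holds with $b_0=\beta$ and with the integral taken from $0$.

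\begin{lem}\label{compact}
Consider a sequence of flows satisfying (\ref{approx}) uniformly, and times $t_n\to\infty$ with $t_n^*/t_n\to\infty$. Suppose that at times $t_nt$, locally uniformly in $t>0$, $M_1$ tends to a constant and $\theta M_{1/3}/M_0\to1$. If $\sigma_n^pt_n\to0$, then a subsequence of
\[
t_n^{-1}x(\xi+\log t_n,t_nt),\qquad t_n^{1/3}\theta(t_nt)
\]
converges locally uniformly, together with the $\xi$ derivative, to an eternal solution of index $\alpha$. If $\sigma_n^pt_n\to\infty$ the same holds with index $0$. The rescalings of a fixed eternal solution are precompact in the same sense, and their limits have the same index.
\end{lem}

\begin{proof}
Lemma \ref{apriori} and the Arzel\`a--Ascoli theorem give convergence of $x$. Since $x\le C(1+d)t$ the moments converge, and hence so does $\theta$. For $d\ge1$ the function $\log q$ is Lipschitz in $\xi$, so $q$ converges there, and then everywhere by (\ref{J}) and (d). We may pass to the limit in (\ref{b1}), since by (c) the part of the integral coming from early times is uniformly small. The index is given by (\ref{b0}).
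\end{proof}

\section{Classification of Eternal Solutions}

\begin{proposition}\label{rigid}
An eternal solution of index $\beta$ is self-similar, with $\kappa=2+3\beta$.
\end{proposition}

We normalize by the largest droplet as in \cite{np1}, and use a coordinate introduced by Conlon and Niethammer \cite{cn}. For fixed $\xi$ we have $x\le C(1+d)t\to0$ as $t\to0$. Since $\pa_tx^{2/3}\le\frac23\theta$, it follows that $x\le Ct$. So the {\it edge} $\mathsf e(t)=\lim_{\xi\to\infty}x(\xi,t)$ is a characteristic with $\mathsf e\asymp t$. Put
\[
v=r^3=x/\mathsf e,\qquad\tau=\log \mathsf e,\qquad\kappa(\tau)=1/\dot{\mathsf e},\qquad y=\int_0^v\frac{dv'}{1-v'^{1/3}} .
\]
The mean of $r$ is $1/(\theta \mathsf e^{1/3})$, and it lies in $[c,1-c]$ by (b). Hence $\kappa(\tau)\asymp1$. Also $d=\xi-\tau+O(1)$ and $1-r\asymp e^{-y/3}$. At fixed $\xi$ we have $\pa_\tau v=-P_{\kappa(\tau)}(v)$, and $P_\kappa=(1-r)(\kappa-r-r^2)$. Let $\kappa_*=2+3\beta$, and let $B$ be a primitive of $\kappa(\tau)-\kappa_*$. Then
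\begin{equation}\label{yB}
\pa_\tau(y+B)=-F(y),\qquad F(y)=\kappa_*-r-r^2>3\beta .
\end{equation}
We shall use repeatedly that
\begin{equation}\label{g}
g(y)=-\frac{F'(y)}{F(y)}=\frac{1+2r}{3r^2}\left[\frac{3\beta}{1-r}+2+r\right]^{-1}\quad\text{is positive and decreasing.}
\end{equation}

Let $\pi_\tau=M_1^{-1}e^{-\xi}q\,d\xi=M_1^{-1}e^{\tau-\xi}dv$, a probability measure on the alive levels. It increases stochastically with $\tau$, because
\begin{equation}\label{flux}
\mathcal J_\tau(\xi):=\pa_\tau\,\pi_\tau((\xi,\infty))=\frac{dt}{d\tau}\frac{\theta}{M_1}\int_\xi^\infty\left[x(\xi')^{1/3}-x(\xi)^{1/3}\right]e^{-\xi'}d\xi'>0 .
\end{equation}
By (b) and (c), $\mathcal J_\tau$ is bounded below on bounded ranges of $d$. Let $w_*(y)$ be the multiple of $\exp[-\int_0^{y_+}1/F]$ for which $\pi_*=w_*\,dv$ is a probability measure. Define
\[
U(\xi,\tau)=M_1e^{\xi-\tau}w_*(y+B).
\]
Then $\int U\,d\pi_\tau=\int w_*(y+B)\,dv$. This exceeds $1$ if $B<0$, and is less than $1$ if $B>0$. From (\ref{yB}),
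\[
\pa_\tau\log U=S,\qquad S=\frac{F(y)}{F(y+B)}-1\ \text{ if }y+B>0,\qquad S=-1\ \text{ if }y+B<0.
\]
By (\ref{g}), $S$ has the sign of $B$, and its positive and negative parts $S_\pm$ are nonincreasing in $\xi$. This leads to a monotonicity formula.

\begin{lem}\label{mon}
Suppose $B$ is bounded and $U=U_+/U_-$, where $U_\pm$ are positive, bounded on bounded time intervals, nonincreasing in $\xi$, and satisfy $\pa_\tau\log U_\pm=S_\pm$. Put
\[
Z(\tau)=\int U_+\,d\pi_\tau=\int U_-\,w_*(y+B)\,dv,\qquad\Omega(\tau)=\sup_{\xi>\xi_*}\max\{U_+,U_-\}.
\]
Then $Z$ is locally Lipschitz, and
\begin{equation}\label{Zi}
Z'\le-\int\mathcal J_\tau\,|\pa_\xi U_+|\,d\xi\qquad\text{almost everywhere on }\{B\le0\}.
\end{equation}
If $B(\tau_0)=0$ and $B>0$ on $(\tau_0,\tau)$ then, regarding $U_-(\cdot,\tau_0)$ as a function of $y$,
\begin{equation}\label{Zii}
Z(\tau)\le\int U_-\big(y+3\beta(\tau-\tau_0),\tau_0\big)\,d\pi_*\le Z(\tau_0).
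\end{equation}
For $\tau_0<\tau_1$ we have $Z(\tau_1)\le Z(\tau_0)$ if $B(\tau_0)\le0$, and $Z(\tau_1)\le\Omega(\tau_0)$ in all cases.
\end{lem}

\begin{proof}
The function $S$ is bounded, and $\pi_\tau$ is Lipschitz in total variation by (\ref{J}). So $Z$ is locally Lipschitz. On $\{B\le0\}$ we have $S_+=0$, and at density points of this set (\ref{Zi}) follows from (\ref{flux}) and the first formula for $Z$.

While $B>0$ the function $U_-$ is constant in time at fixed $\xi$, and $w_*(y+B)\le w_*(y)$. By (\ref{yB}), the level at position $y$ at time $\tau$ was to the right of $y+3\beta(\tau-\tau_0)$ at time $\tau_0$. So (\ref{Zii}) follows from the second formula for $Z$.

If $B(\tau_0)\le0$, we integrate $Z'$ over $\{B\le0\}$ and over the components of $\{B>0\}$ to get $Z(\tau_1)\le Z(\tau_0)$. If $B(\tau_0)>0$, the second formula gives $Z\le\Omega(\tau_0)$ up to the next zero of $B$.
\end{proof}

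\begin{proof}[Proof of Proposition \ref{rigid} for $\beta>0$]
By (\ref{b1}) we have $q\le Cte^{-\beta d}$, and hence $b_1\le Ce^{-\beta d}$ for $d\ge1$. Therefore $y=3\beta d+O(1)$, and $\pa_\xi y\to3\beta$ as $d\to\infty$. Since $F-3\beta=O(e^{-\beta d})$, (\ref{yB}) gives
\[
y+B+3\beta\tau=3\beta\xi+\text{constant}+O(e^{-\beta d}).
\]
Thus $B$ is bounded, and as $\tau\to-\infty$ the function $U$ has a limit independent of $\xi$. We choose the constant in $B$ so that this limit is $1$. As $|S|\le Ce^{-\beta d}$, Lemma \ref{mon} applies with $U_\pm=\exp\int_{-\infty}^\tau S_\pm$, and $1\le U_\pm\le1+Ce^{-y/3}$.

Suppose that $Z(\tau_1)>1+\ve$. Then $Z>1+\ve$ at all earlier times with $B\le0$. At such times $U_+$ drops by at least $\ve/2$ over a bounded range of $d$, so $Z'\le-c(\ve)$ by (\ref{Zi}).

Next let $(\tau_0,\tau)$ be a component of $\{B>0\}\cap(-\infty,\tau_1)$, so that $Z(\tau)>1+\ve$. It is bounded, since otherwise $U_-=1$ and $Z(\tau)\le1$. By (\ref{Zii}) its length $l$ is at most $C(\ve)$, and
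\[
Z(\tau_0)-Z(\tau)\ge\int\pi_*\big((y-3\beta l,y]\big)\,|\pa_yU_-(y,\tau_0)|\,dy\ge c(\ve)\,l .
\]
For the last inequality we used $\int\pi_*([0,y])\,|\pa_yU_-|\,dy=Z(\tau_0)-1>\ve$, of which at least $\ve/2$ comes from $y\le C(\ve)$.

It follows that $Z$ is unbounded as $\tau\to-\infty$, which is false. Hence $Z\le1$ and $U_+\equiv1$, so $B\le0$. Then $U\le1$, which forces $B\ge0$. Thus $B\equiv0$ and $U\equiv1$.
\end{proof}

For $\beta=0$ we first have to determine the behavior near the edge.

\begin{lem}\label{edge}
If $\beta=0$ then $B$ is bounded, and $V=e^{y/3}$ satisfies $\pa_\xi V\asymp1$. The constant in $B$ can be chosen so that $\pa_\xi\log U\to0$ as $\tau\to-\infty$, locally uniformly in $\xi$.
\end{lem}

\begin{proof}
Let $H=e^{B/3}$. The product $VF$ is comparable to $1$ and has a limit as $y\to\infty$. From (\ref{yB}),
\begin{equation}\label{HV}
\pa_\tau(HV)=-\tfrac13HVF,\qquad\pa_\tau\log(H\pa_\xi V)=f:=\frac{(1-r)^2(1+3r+r^2)}{3r^2}.
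\end{equation}
By (c), for any two fixed levels the ratio of the values of $q$ tends to $1$ as $\tau\to-\infty$. So does the ratio of the values of $1-v=\mathsf e^{-1}\int_\xi^\infty q$, and hence that of $\pa_\xi V$. Since $f$ is decreasing, we obtain
\begin{equation}\label{btilde}
\tilde b:=-\pa_\xi\log\pa_\xi V=\int_{-\infty}^\tau|\pa_\xi f|\,d\tau'\ge0 .
\end{equation}
So $V$ is concave in $\xi$, and $V\le C(1+d)$. As $HV$ decreases at fixed $\xi$, we get $H(\tau)\ge c/|\tau|$ for $\tau\le-1$. Thus every eternal solution of index $0$ satisfies
\begin{equation}\label{Hinf}
\int_{-\infty}^0H\,d\tau=\infty .
\end{equation}

We claim that $v\to1$ as $d\to\infty$, uniformly in $\tau$. If not, Lemma \ref{compact} yields an eternal solution of index $0$ together with a characteristic, the limit of the rescaled edges, which is comparable to $t$ and lies strictly above the new edge. In the variables of the new solution write it as $v=1+\delta(\tau)$, with $0<\delta\le C$. Convexity of $P_\kappa$ gives $\delta'\le\frac13(\kappa-2)\delta-c\delta^2$, that is $(H/\delta)'\ge cH$. This contradicts (\ref{Hinf}), and the claim follows.

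For $d\ge1$ we have $|\pa_\xi f|\le C(1-v)\pa_\xi v$ and $b_1\asymp\int_{-\infty}^\tau\pa_\xi v\,d\tau'$. By the claim, $\tilde b/b_1\to0$ uniformly as $d\to\infty$. On the other hand, concavity gives
\[
b_1=\tilde b+(1+r^{-2})\,\pa_\xi\log V\le\tilde b+C/d .
\]
Hence $\tilde b\le1/(4d)$ for large $d$, and so $V\ge cd^{3/4}$. Since $f\le Cr^{-2}V^{-2}$, the integral of $f$ over the whole life of a level is uniformly bounded.

By (\ref{HV}), $H\pa_\xi V$ has a positive limit as $\tau\to-\infty$ and stays uniformly comparable to it. We saw that the limit cannot depend on $\xi$. At $d=0$ we have $\pa_\xi V\asymp1$. Therefore $H\asymp1$, and $\pa_\xi V\asymp1$ everywhere. Finally,
\[
\pa_\xi\log U=1-\frac{3H\pa_\xi V}{e^{(y+B)/3}F(y+B)},
\]
and we multiply $H$ by the constant which makes the quotient tend to $1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{rigid} for $\beta=0$]
Now $g$ decreases to $1/3$, so $S_\pm$ decreases to $(e^{B/3}-1)_\pm$ as $\xi\to\infty$. For large $d$ we have $|g'|\le C/d$ and $\pa_\xi y\le C/d$ by Lemma \ref{edge}, whence $|\pa_\xi S|\le C|B|d^{-2}$. Fix a level $\xi_0$ alive at $\tau=0$ and put
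\[
\log U_\pm(\xi,\tau)=c_\pm+\lim_{s\to-\infty}\left[\int_s^\tau S_\pm(\xi,\cdot)-\int_s^0S_\pm(\xi_0,\cdot)\right].
\]
By Lemma \ref{edge} we have $U=U_+/U_-$ for suitable constants $c_\pm$, so Lemma \ref{mon} applies. Moreover
\begin{equation}\label{osc}
0\le\log\frac{U_\pm(\xi_*,\tau)}{U_\pm(\xi_*+d,\tau)}\le C\sup_{(-\infty,\tau]}|B|^{1/3}+C\int_0^\infty|B(\tau-s)|\left[\frac1{1+s}-\frac1{1+s+d}\right]ds .
\end{equation}
The first term accounts for a bounded time interval before $\tau$. There we use that $F$ is H\"older continuous of order $1/3$, and that by (d) a level spends a time $O(\sup|B|)$ in the region $y+B<0$.

We have $U\asymp1$ for $d\le1$, so (\ref{osc}) gives $Z\asymp\Omega$. Hence $\Omega(\tau_1)\le C\Omega(\tau_0)$ for $\tau_0<\tau_1$. Consider the level which dies at time $\tau_1$. Between $\tau_0$ and $\tau_1$ its value of $\log U_\pm$ increases by at least $\int(e^{B/3}-1)_\pm$. It follows that $\int_{\tau_0}^{\tau_1}|B|$ is at most $C$ plus $C$ times the right side of (\ref{osc}), taken at $\tau=\tau_0$ and $d=\tau_1-\tau_0+O(1)$.

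Since $B$ is bounded, this gives $\int_{\tau_0}^{\tau_1}|B|\le C\log(2+\tau_1-\tau_0)$. With this estimate the right side of (\ref{osc}) is bounded uniformly in $d$. Repeating the argument, we get $\int_{\mathbb R}|B|<\infty$.

As $B$ is Lipschitz, it tends to $0$ as $\tau\to-\infty$, and so does the right side of (\ref{osc}), uniformly in $d$. The functions $U_\pm(\infty,\tau)$ have logarithmic derivatives $(e^{B/3}-1)_\pm$, so they have positive limits as $\tau\to-\infty$. These limits have a common value $\Omega_0$, because $\int U\,d\pi_\tau\to1$. Thus $\Omega(\tau)\to\Omega_0$, and Lemma \ref{mon} yields
\[
\Omega_0\exp\int_{-\infty}^\tau(e^{B/3}-1)_+\ \le\ Z(\tau)\ \le\ \Omega_0 .
\]
Hence $B\le0$. Then $U_+=\Omega_0\le U_-$, so $U\le1$ and $B\ge0$. Again $B\equiv0$ and $U\equiv1$.
\end{proof}

\section{Estimates on the Linearized Field Equation}

Let $K=|\log h|^{2/3}$ and $p'=\min\{p,1\}$. A {\it reference system} on $[t_0,t_1]\subset[1,h^{-6}]$ consists of a number $\sigma$, with $\sigma=0$ or $\sigma\asymp h^{3/2}$, a field $\theta$ on $[1,h^{-7}]$, and a law $\nu$ of labels with tail $W(a)=\nu((a,\infty))$. These may depend on $h$, and must satisfy:
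\begin{enumerate}
\item[(R1)] The bounds (\ref{approx}) hold. As $h\to0$ and $t\to\infty$, $M_1$ tends to a constant and $\theta M_{1/3}/M_0\to1$.
\item[(R2)] For $t\ge t_0$ the mass $\int X_+\,d\nu$ is constant. Equivalently $\theta m=W(a_*)$, where $m(t)=\int X_+^{1/3}d\nu$.
\item[(R3)] $W(1+K\sigma)=0$ and $W\le C\hat W$. On $[-1,1+K\sigma/2]$ we have $W\asymp\hat W$, and $W/\hat W\to1$ there as $h\to0$ and $(1-a)_+\to0$.
\item[(R4)] $\nu\{|a-a_*(t)|\le\epsilon\,\vs(t)\}\prec\epsilon^{p'}/t$ for $t_0\le t\le t_1$, whenever $\epsilon$ is a fixed positive power of $h$.
\end{enumerate}
In particular $W(a_*)\asymp1/t$ and $m\asymp t^{-2/3}$ on $[t_0,t_1]$. For alive labels define
\[
\omega_0=X^{1/3}/J,\qquad\omega_1=1/(3X^{2/3}J),
\]
and put $\omega_0=\omega_1=0$ for dead labels. From (\ref{flow}) and (\ref{J}) we have $\pa_t\omega_0=-\omega_1$.

\begin{lem}\label{Jlem}
For $t\le t_1$ and $a_*(t)<a\le1+2K\vs(t)$,
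\begin{equation}\label{Jb}
t/\vs\prec J\prec t/\vs,\qquad X\prec t,\qquad|\pa_a\log J|\prec\vs^{-1}(t/X)^{2/3}.
\end{equation}
If $\sigma=0$ and $a\le1+t^{-\alpha}$, these bounds hold with constants. For $s<t$ the function $J(a,t)\omega_1(a,s)$ is decreasing in $a>a_*(t)$, and for every $\eta>0$,
\begin{equation}\label{kb}
J(a,t)\,\omega_1(a,s)\le C_\eta\left(\frac ts\right)^{1+\eta/2}\frac{\vs(s)}{\vs(t)}\,\min\{s,t-s\}^{-2/3}.
\end{equation}
\end{lem}

\begin{proof}
For $0\le d\le1$ we have $J\asymp t/a'(\log t)$ by (b). With (\ref{b0}) and $a_*\ge1-Ct^{-\alpha}$, this gives the upper bounds on $J$ and $X$. The last bound in (\ref{Jb}) follows from $|\pa_a\log J|=\frac29\int\theta X^{-5/3}J\,ds$ and (d).

Beyond depth $1$, the function $J$ drops by a factor of at most $e^{CK}\prec1$. Indeed, if $\sigma^pt\le1$, the computation just made gives $|\pa_a\log J|\le Ct^\alpha$ there. If $\sigma^pt>1$, the level of $a$ is at most $CK^2$, and we use $-\pa_\xi\log J=b_1$ and (c).

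The monotonicity follows from (\ref{J}). For (\ref{kb}) take $a=a_*(t)$. By (b) and (c) we have $J(a,s)\ge cJ(a_*(s),s)\exp[-C\sqrt{\log(t/s)}]$. Now use (\ref{b0}) and (d).
\end{proof}

Let $\Gamma_t=(m(t)-\Delta)^{-1}$ on $\T$. Its kernel $\Gamma_t(z)$ is the periodization of $e^{-\sqrt m|z|}/4\pi|z|$, so the screening length is of order $t^{1/3}\le L$. We shall see that the time integral of the field fluctuation nearly satisfies
\begin{equation}\label{lin}
\Psi(t)+\Gamma_t\int_{t_0}^tk(t,s)\Psi(s)\,ds=N(t),\qquad k(t,s)=\int_{a>a_*(t)}J(a,t)\,\omega_1(a,s)\,d\nu .
\end{equation}
For $\eta>0$ define the weight
\[
\varpi(t)=t^{2/3+\eta}/\vs(t).
\]

\begin{proposition}\label{linear}
Let $\|\cdot\|$ be the norm of $L^\infty(\T)$, or of $L^1(\T;\mathcal H)$ for a Hilbert space $\mathcal H$. For every $\eta>0$ and small $h$, the solution of (\ref{lin}) satisfies
\[
\sup_{[t_0,t_1]}\|\Psi\|/\varpi\ \le\ C_\eta\sup_{[t_0,t_1]}\|N\|/\varpi .
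\]
\end{proposition}

\begin{proof}
Let $\mathsf k$ be the Volterra operator with kernel $k(t,s)/m(t)$, so that (\ref{lin}) reads $(I+m\Gamma\mathsf k)\Psi=N$. By (\ref{kb}),
\begin{equation}\label{dom}
\frac{k(t,s)\varpi(s)}{m(t)\varpi(t)}\le\frac Cs\left(\frac st\right)^{\eta/2}\left(\frac{s}{\min\{s,t-s\}}\right)^{2/3}.
\end{equation}
Thus $\mathsf k$ is bounded in the weighted norm, and has small norm on short intervals of $\log t$.

Let $h\to0$ and $t\to\infty$, with $\sigma^pt\to0$ or $\sigma^pt\to\infty$. By Lemma \ref{compact}, Proposition \ref{rigid}, (R3) and dominated convergence, the left side of (\ref{dom}) then approaches in $L^1(ds)$ the corresponding kernel for the self-similar solution of index $\beta=\alpha$ or $\beta=0$, with weight $t^{2/3+\beta+\eta}$. The limiting operator $\mathsf k_*$ is a convolution in $\log t$.

We claim that $I+\mathsf k_*$ has a bounded causal inverse. By the Paley--Wiener theorem \cite[Ch.~2]{gls}, an integrable convolution kernel on the half line has an integrable resolvent if its Laplace transform omits $-1$ in the closed right half plane. So we must show that $(I+\mathsf k_*)t^{2/3+\lambda}\ne0$ for $\Re\lambda>\beta$. We reduce this to the monotonicity of a kernel, in the spirit of \cite{cd1}.

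Write $P=P_\kappa$ with $\kappa=2+3\beta$. Regard functions $f$ of $v$ as functions of $\xi=\int_0^v1/P$, and set
\[
\langle f\rangle_s=\int f(\xi+s)\,d\pi_*,\qquad\mathcal Lf=\int_0^\infty e^{-\lambda s}\langle f\rangle_s\,ds .
\]
Then $\mathcal L[\lambda f-\pa_\xi f]=\langle f\rangle_0$. Since $\pa_t\omega_0=-\omega_1$,
\[
m\Psi(t)+\int_0^tk\Psi\,ds=\int_{a>a_*}J(a,t)\int_0^t\omega_0(a,s)\Psi'(s)\,ds\,d\nu .
\]
For the self-similar solution $q=\mathsf eP$. Hence $(I+\mathsf k_*)t^{2/3+\lambda}$ is a nonzero multiple of $\mathcal L[r/P]$.

The function $f=v/P-1=[(\kappa+1)r-\kappa]/P$ has $\langle f\rangle_0=0$ and $\pa_\xi f=[\kappa-\frac23(\kappa+1)r]/P$. Therefore
\[
(\lambda+\tfrac23)(\kappa+1)\,\mathcal L[r/P]=(\lambda+1)\,\kappa\,\mathcal L[1/P].
\]
So $\mathcal L[r/P]=0$ would imply $\mathcal L[1/F]=\mathcal L[(1-r)/P]=0$. But $\pa_\xi(1/F)=g$, whence
\[
\lambda^2\mathcal L[1/F]=\lambda\langle1/F\rangle_0+\langle g\rangle_0+\int_0^\infty e^{-\lambda s}\,d\langle g\rangle_s .
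\]
By (\ref{g}) this has positive real part, and the claim is proved.

Now fix $t\le t_1$ and take a smooth Littlewood--Paley decomposition in space. It has one piece for frequencies below $t^{-1/3}$, and one for each dyadic frequency $n\ge t^{-1/3}$. Each piece of $\Psi$ solves (\ref{lin}) with the corresponding piece of $N$. On the piece of frequency $n$, Bernstein's inequalities give
\[
\|I-m\Gamma_s\|\le Cn^2s^{2/3},\qquad\|m\Gamma_s\|\le\min\{1,Cn^{-2}s^{-2/3}\}.
\]
The first bound also holds on the lowest piece, with $n=t^{-1/3}$.

Hence for each piece we can split $[t_0,t]$ into a bounded number of intervals, on each of which $m\Gamma\mathsf k$ either has norm at most $1/2$ or is a small perturbation of one of the operators $\mathsf k_*$. Here we cut into short intervals the bounded ranges of $\log s$ near $s=1$, $s=\sigma^{-p}$ and $s=n^{-3}$. Solving successively on these intervals, we obtain the desired estimate for each piece, with a uniform constant. Finally $\Psi(t)=N(t)-m\Gamma_t\mathsf k\Psi(t)$, and the factors $Cn^{-2}t^{-2/3}$ are summable over the pieces.
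\end{proof}

\section{Stability of the Monopole System}

Let $\chi_j$ be $6/\pi$ times the indicator function of the ball of radius $h/2$ about $j$, so that $\int\chi_j=h^3$. From now on $\langle f\rangle_j$ denotes the average of $f$ over this ball. Since $\Delta G$ is constant away from the origin, the mean value theorem shows that the last two equations of (\ref{mono}) are equivalent to the existence of a function $u$ on $\T$ with
\begin{equation}\label{field}
\Delta u=\sum_j\dot x_j\chi_j,\qquad u_j=\langle u\rangle_j+g_h\dot x_j,
\end{equation}
where $g_h=O(h^2)$ is a constant. We have $\sum\dot x_j\langle u\rangle_j=-h^{-3}\int|\nabla u|^2$. So the linear system for $\dot x$ and $u$ is uniquely solvable as long as $|g_h|R_j<1$ for all $j$, and its solution stays bounded when a radius tends to $0$. Hence (\ref{mono}) has a unique solution, through the finitely many extinctions, as long as $|g_h|R_j\le1/2$.

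The rest of this section is deterministic. Fix a reference system, $\eta>0$, and $\rho=h^{c'}$ with $0<c'<1$. Let $0<\epsilon'\le\epsilon$ satisfy
\begin{equation}\label{par}
\epsilon\,t_1^\eta\le\rho\,\vs(t_1),\qquad h^2t\le\epsilon'\varpi(t)\quad\text{for }t_0\le t\le t_1 .
\end{equation}
For each dyadic range of $t$, partition $\T$ into boxes which are unions of lattice cells and have sides comparable to $\rho t^{1/3}$. For a sequence $f=(f_j)$, let $[f]$ be the function equal on each box to the average of $f$ over the sites of the box. Put $\mathcal S_tf=\Gamma_t\sum_jf_j\chi_j$.

Given labels $\ta_j\le1+K\sigma$, define
\begin{gather*}
\tilde x_j(t)=X(\ta_j,t)_+,\qquad N(t)=-\mathcal S_t\big(\tilde x(t)-\tilde x(t_0)\big),\\
\mathcal A_t=\{j:\ta_j\ge a_*(t)-\rho^{1/4}\vs(t)\}.
\end{gather*}
We assume that for $t_0\le t\le t_1$:
\begin{enumerate}
\item[(E1)] $h^3\#(\mathcal A_t\cap Q)\prec\rho^2t_1^{-1/3}l+l^3/t$ for every cube $Q$ of side $l\ge h$.
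\item[(E2)] $|[1_{\ta>a}]-W(a)|\prec\rho/t$ for $a\ge a_*(t)-2\rho^{1/4}\vs(t)$.
\item[(E3)] $|N|\prec\epsilon\varpi$, and $|N(z,t)-N(z',t)|\prec\epsilon'\varpi(t)$ for $|z-z'|\le\rho^{1/2}t^{1/3}$.
\end{enumerate}

\begin{lem}\label{avg}
Let $t_0\le s\le t$, and let $f$ be supported in $\mathcal A_s$ with $|f|\le1$. Then $|\mathcal S_tf|\prec t^{2/3}/s$. If $s=t$, then also $|[f]|\prec1/t$ and $|\mathcal S_tf-\Gamma_t[f]|\prec\rho t^{-1/3}$.
\end{lem}

\begin{proof}
We work in $\mathbb R^3$ with periodic data. There
\[
\Gamma_t\chi_j(z)\le Ch^3(h+|z-j|)^{-1}\exp[-c|z-j|/t^{1/3}].
\]
Summing over dyadic shells with (E1) gives the first bound, and (E1) gives the second directly. For the third, the boxes within distance $C\rho t^{1/3}$ of $z$ contribute $O_\prec(\rho^2t^{-1/3})$ to each term. On any other box $\sum f_j\chi_j$ and $[f]$ have the same integral. These boxes contribute $O_\prec(\rho t^{1/3}\|\nabla\Gamma_t\|_{L^1}/t)$ to the difference, and $\|\nabla\Gamma_t\|_{L^1}\le Ct^{1/3}$.
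\end{proof}

We describe a solution of (\ref{mono}) by labels $A_j(t)$ with $x_j(t)=X(A_j(t),t)_+$. The label is held fixed once the droplet has died. Put
\[
\Phi(t)=\int_{t_0}^t(u-\theta)\,ds,\qquad\Phi_j(t)=\int_{t_0}^t(u_j-\theta)\,ds,
\]
where $u_j$ is defined at every site by (\ref{field}).

\begin{proposition}\label{stab}
Assume (\ref{par}), (E1)--(E3) and $|A_j(t_0)-\ta_j|\le\epsilon'$ for all $j$. Then the solution of (\ref{mono}) exists on $[t_0,t_1]$. If $\Psi$ solves (\ref{lin}), then
\[
|A_j(t)-\ta_j|\prec\epsilon t^\eta,\qquad|\Phi-\Psi|\prec(\epsilon'+\rho^c\epsilon)\varpi,
\]
where $c>0$ depends only on $p$ and $\eta$.
\end{proposition}

\begin{proof}
We work on the maximal interval on which
\begin{equation}\label{boot}
|A_j(t)-\ta_j|\le\rho^{1/2}\vs(t)\qquad\text{for all }j .
\end{equation}
There all droplets lie in $\mathcal A_t$. By (\ref{Jb}) and (\ref{par}) we have $x_j\prec t$ and $|g_h|R_j\prec\rho$, so the solution can be continued. Also
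\begin{equation}\label{self}
|\Phi_j-\langle\Phi\rangle_j|\prec h^2t\le\epsilon'\varpi .
\end{equation}
Call $j$ {\it marginal} at time $t$ if $|\ta_j-a_*(t)|\le\rho^{1/4}\vs(t)$, and {\it regular} if $j\in\mathcal A_t$ is not marginal. By (R4) and (E2), the fraction of marginal sites in each box is $O_\prec(\rho^c/t)$. Since $|x_j-\tilde x_j|\prec\rho^{1/2}t$, we conclude from (E2) that
\begin{equation}\label{means}
[1_{x>0}]=W(a_*)+O_\prec(\rho^c/t),\qquad[R]=m+O_\prec(\rho^ct^{-2/3}).
\end{equation}

{\it Step 1: the instantaneous field.} Let $\varphi=u-\theta$ and $Y=1+t^{1/3}\|\varphi\|_\infty$. By (\ref{field}) we have $\dot x_j=(R_j\langle u\rangle_j-1)/(1-g_hR_j)=O_\prec(Y)$ for alive $j$. By Lemma \ref{avg},
\[
\varphi=\Gamma_t(m\varphi)-\mathcal S_t\dot x=\Gamma_t(m\varphi-[\dot x])+O_\prec(\rho Yt^{-1/3}).
\]
The first term on the right has gradient $O_\prec(Yt^{-2/3})$. So $\varphi$ oscillates by $O_\prec(\rho Yt^{-1/3})$ on each box. Now (\ref{means}) and (R2) give $[\dot x]=m\varphi+O_\prec(\rho^cY/t)$. Hence $Y-1\prec\rho^cY$, and therefore
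\begin{equation}\label{uj}
|u_j-\theta|\prec\rho^ct^{-1/3}.
\end{equation}
In particular the true trajectories satisfy the bound (d), with the same proof.

{\it Step 2: motion of the labels.} We have $\dot A_j=(u_j-\theta)\,\omega_0(A_j,t)$, so $|\dot A_j|\prec\rho^c/J$. From (\ref{Jb}) we get $|\pa_a\omega_0|\prec X^{-2/3}$. The total time derivative of $\omega_0(A_j(t),t)$ is therefore $-(1+O_\prec(\rho^c))\omega_1$. Integrating by parts, we obtain
\begin{equation}\label{label}
A_j(t)-A_j(t_0)=\omega_0(A_j(t),t)\Phi_j(t)+\int_{t_0}^t\big(1+O_\prec(\rho^c)\big)\,\omega_1(A_j(s),s)\,\Phi_j(s)\,ds .
\end{equation}
Let $D=\epsilon+\sup_{[t_0,t]}\|\Phi\|_\infty/\varpi$. By (\ref{Jb}), (\ref{self}) and (d),
\begin{equation}\label{AD}
|A_j(t)-\ta_j|\prec Dt^\eta .
\end{equation}

{\it Step 3: linearization.} Let $j$ be regular at time $t$. By (\ref{Jb}) and (d) we have $\rho^{1/4}s\prec X(\ta_j,s)$ for $s\le t$. By (\ref{Jb}) and (\ref{boot}), the functions $X(\cdot,s)$ and $J(\cdot,s)$ then change by factors $1+O_\prec(\rho^{1/4})$ between $\ta_j$ and $A_j(s)$. Hence (\ref{label}) yields
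\begin{multline}\label{linear1}
x_j(t)-\tilde x_j(t)=1_{\ta_j>a_*(t)}\left[\tilde x_j(t)^{1/3}\langle\Phi(t)\rangle_j+\int_{t_0}^tJ(\ta_j,t)\,\omega_1(\ta_j,s)\langle\Phi(s)\rangle_j\,ds\right]\\
+O_\prec\big((\epsilon'+\rho^cD)\,t^{1/3}\varpi\big).
\end{multline}
For every $j$, the left side and the main term on the right are $O_\prec(Dt^{1/3}\varpi)$, by (\ref{AD}) and (\ref{kb}). Both vanish for $j\notin\mathcal A_t$.

{\it Step 4: averaging.} Integrating (\ref{field}) in time, we have
\[
\Phi=N+\Gamma_t(m\Phi)-\mathcal S_t(x-\tilde x)(t)+\mathcal S_t(x-\tilde x)(t_0).
\]
The last term is $O_\prec(\epsilon'\varpi)$ by Lemma \ref{avg}. The same lemma gives
\begin{equation}\label{Phi}
\Phi=N+\Gamma_t\big(m\Phi-[x-\tilde x]\big)+O_\prec\big((\epsilon'+\rho D)\varpi\big).
\end{equation}
The middle term has gradient $O_\prec(Dt^{-1/3}\varpi)$. Using (E3), we see that for each $s\le t$ the function $\Phi(s)$ oscillates by $O_\prec((\epsilon'+\rho^{1/2}D)\varpi(s))$ over distances up to $\rho^{1/2}s^{1/3}$. For $s\ge\rho t$ this distance exceeds the diameter of the boxes used at time $t$. By (\ref{kb}), the times $s\le\rho t$ contribute only $O_\prec(\rho^{\eta/2}Dt^{1/3}\varpi)$ to (\ref{linear1}). So in (\ref{linear1}) we may replace $\langle\Phi(s)\rangle_j$ by $\Phi(z,s)$, for any point $z$ in the box of $j$.

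The coefficients in (\ref{linear1}) are monotone functions of $\ta_j>a_*(t)$. We can therefore average them over a box by (E2). Marginal sites are rare, and we obtain
\[
[x-\tilde x]=m\Phi+\int_{t_0}^tk(t,s)\Phi(s)\,ds+O_\prec\big((\epsilon'+\rho^cD)\,t^{-2/3}\varpi\big).
\]
By (\ref{Phi}), $\Phi$ solves (\ref{lin}) with an error $O_\prec((\epsilon'+\rho^cD)\varpi)$. Proposition \ref{linear} gives $D\prec\epsilon+\rho^cD$, whence $D\prec\epsilon$. It also gives the bound on $\Phi-\Psi$. Finally (\ref{AD}) and (\ref{par}) give $|A_j-\ta_j|\prec\epsilon t^\eta\le\rho\vs(t)$. This improves (\ref{boot}), so the maximal interval is $[t_0,t_1]$.
\end{proof}

\section{The Gaussian Shift: Proof of Theorems 1.1 and 1.2}

It is convenient to give an empty site the label $a_j=-2$. Let $\mu$ be the resulting law of $a_j$. Put $T=h^{-\delta}$, where $\delta>0$ is small, depending only on $\mu$ and $\gamma$.

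All random estimates below hold with overwhelming probability. There are only polynomially many sites. So an estimate for fixed $z,t,a$ becomes uniform by taking a net of polynomial size, and using H\"older continuity in $z,t$ or monotonicity in $a$. We use that (\ref{lsw}) has a global solution, transported by (\ref{flow}), for any compactly supported initial measure \cite{np2}.

\subsection*{The interval $[1,T^2]$}
Let $\theta$ be the field of the LSW solution with data $\mu$. By (\ref{data}) it forms a reference system with $\sigma=0$ and $\nu=\mu$. We apply Proposition \ref{stab} on $[1,T^2]$ with
\[
\ta_j=a_j,\qquad\eta=1,\qquad\rho=h^{1/10},\qquad\epsilon=h^{3/2},\qquad\epsilon'=\rho^{1/4}\epsilon .
\]
For small $\delta$, (\ref{par}) is clear, and (E1), (E2) follow from the Chernoff bound. We have
\[
N(z,t)=-\sum_j\Gamma_t\chi_j(z)f_t(a_j),\qquad f_t(a)=X(a,t)_+-a_+,
\]
where $f_t$ has mean zero and $|f_t|\le Ct$. For any kernel $\Gamma$, the Cauchy--Schwarz inequality gives
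\begin{equation}\label{CS}
\sum_j|\Gamma*\chi_j(z)|^2\le2h^3\|\Gamma\|_{L^2}^2 .
\end{equation}
Also $\|\Gamma_t\|_{L^2}^2\le Ct^{1/3}$ and $\|\Gamma_t(\cdot+z)-\Gamma_t\|_{L^2}^2\le C|z|$. So (E3) follows from Hoeffding's inequality. We conclude that, for small $\delta$ and $t\le T^2$,
\begin{equation}\label{phase1}
|A_j(t)-a_j|\prec h^{3/2}T^2,\qquad|\Phi_j(t)-\langle\Psi(t)\rangle_j|\le h^{3/2}T^{-2}.
\end{equation}

The linear field is a sum of independent variables. Let $\mathcal H$ be the space of mean zero functions in $L^2(\mu)$, and let $\psi^0_t(z,a)$ solve (\ref{lin}) with right side $-\Gamma_t(z)f_t(a)$. Then
\[
\langle\Psi(t)\rangle_j=\sum_i\psi_t(j-i,a_i),\qquad\psi_t=h^{-3}\chi_0*\chi_0*\psi^0_t .
\]

\begin{lem}\label{kernel}
There is $c_1\in(0,1/2)$ such that for $t\le T^2$,
\begin{gather}
\|\psi^0_t\|_{L^2(\T;\mathcal H)}+\|\psi^0_t+\Gamma_tf_t\|_{L^\infty(\T;\mathcal H)}\le Ct^{2/3+\alpha-c_1},\label{L2}\\
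|\psi_t(z,a)|\le Ch^2t^Ce^{-c|z|/t^{1/3}}.\label{ptw}
\end{gather}
The constants do not depend on $\delta$.
\end{lem}

\begin{proof}
Choose $c_1<\min\{\alpha,1/2\}$. We have $\|f_t\|_{\mathcal H}\le Ct^{1/2}$, so Proposition \ref{linear} applies in $L^1(\T;\mathcal H)$ with $\eta=1/2-c_1$. With (\ref{dom}) it shows that $E_t=\int k(t,s)\psi^0_s\,ds$ has $L^1$ norm at most $Ct^{\alpha+1/2-c_1}$. Now $\psi^0_t=-\Gamma_tf_t-\Gamma_t*E_t$ and $\|\Gamma_t\|_{L^2}\le Ct^{1/6}$, so Young's inequality bounds the first term in (\ref{L2}). By (\ref{dom}) again, $E_t$ obeys in $L^2$ the same bound as in $L^1$. This bounds the second term.

Let $\Gamma'$ be the kernel of $(m'-\Delta)^{-1}$, where $m'=\frac12\min_{[1,t]}m$. For $s\le t$ the resolvent identity gives $\Gamma_s\le\Gamma'$ and $m(s)\Gamma_s*\Gamma'\le2\Gamma'$. By (\ref{dom}) and Gronwall's inequality in $\log s$, we get $|\psi^0_t|\le Ct^C\Gamma'$. This implies (\ref{ptw}).
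\end{proof}

Let $\ell=T^{1/3}|\log h|^2$ and define
\begin{equation}\label{zeta}
\zeta_j^0=\sum_{0<|i-j|\le\ell}\ \int_1^T\omega_1(1,s)\,\psi_s(j-i,a_i)\,ds .
\end{equation}
Let $\sigma^2$ be its variance. Let $\zeta_j$ be $\zeta^0_j$ truncated at $\pm K\sigma$, and from now on put $\ta_j=a_j+\zeta_j$. The $\zeta_j$ are identically distributed, and $\zeta_j$ is independent of $a_j$.

\begin{lem}\label{gauss}
We have $\sigma\asymp h^{3/2}$, and
\begin{equation}\label{cramer}
\PP(\zeta_j>\sigma s)/\PP(\mathcal N>s)\to1\qquad\text{uniformly for }s<K .
\end{equation}
There is $c_2>0$ such that, with overwhelming probability, the volumes at time $T^2$ are given by labels satisfying $|A_j(T^2)-\ta_j|\le h^{3/2}T^{-c_2}$.
\end{lem}

\begin{proof}
We have $\omega_1(1,s)\le Cs^{-5/3-\alpha}$, so (\ref{CS}) and (\ref{L2}) give $\sigma\le Ch^{3/2}$. For the lower bound put $\bar f=\int_1^T\omega_1(1,s)f_s\,ds$. By (\ref{L2}),
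\[
\left\|\int_1^T\omega_1(1,s)\psi_s^0(z)\,ds+\frac{\bar f}{4\pi|z|}\right\|_{\mathcal H}\le C\qquad\text{for }|z|\le1 .
\]
The largest droplet of an LSW solution grows, so $f_s(1)>0$ for $s>1$. Also $f_s\ge-1$. By Fatou's lemma, $\bar f\ge c$ on a fixed interval $(1-c,1)$ for all large $T$, and so $\|\bar f\|_{\mathcal H}\ge c$. Therefore each of the $ch^{-3}$ sites in a small fixed spherical shell about $j$ contributes at least $ch^6$ to $\sigma^2$.

By (\ref{ptw}), each term of (\ref{zeta}) is bounded by $h^{1/4}\sigma$. Feller's form of Cram\'er's theorem \cite{feller} states that a sum of independent centered variables, with total variance $\sigma^2$ and terms bounded by $\lambda\sigma$, exceeds $\sigma s$ with probability $\PP(\mathcal N>s)[1+O(\lambda(1+s^3))]$, provided $s\ge0$ and $\lambda(1+s^3)$ is small. Together with the central limit theorem for $s<0$, this gives (\ref{cramer}). It also shows that $\zeta_j=\zeta_j^0$ with overwhelming probability.

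Bernstein's inequality, Lemma \ref{kernel} and (\ref{phase1}) give
\begin{equation}\label{Phij}
|\Phi_j(s)|\prec h^{3/2}s^{2/3+\alpha-c_1}
\end{equation}
on a fine net of times $s\le T^2$. By (\ref{uj}) it then holds for all $s\le T^2$.

Suppose that $a_j\ge a_*(T^2/2)$, and use (\ref{label}) at $t=T^2$. By (\ref{Phij}), the boundary term and the times $s\ge T$ contribute $O_\prec(h^{3/2}T^{-c_1})$. For $s\le T$ we have $|A_j(s)-1|\le CT^{-2\alpha}$, so $\omega_1(A_j(s),s)=\omega_1(1,s)[1+O(T^{-\alpha})]$ by Lemma \ref{Jlem}. We replace $\Phi_j$ by $\langle\Psi\rangle_j$ using (\ref{phase1}), and drop the terms $i=j$ and $|i-j|>\ell$ using (\ref{ptw}). This gives the last assertion for such $j$.

If $a_j<a_*(T^2/2)$, then $A_j(T^2)$ and $\ta_j$ are both dead at time $T^2$. Indeed $\dot a_*=1/J(a_*,t)$, so $a_*(T^2)-a_*(T^2/2)\ge cT^{-2\alpha}\ge h$. In this case we may reset $A_j(T^2)=\ta_j$.
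\end{proof}

\subsection*{The interval $[T^2,\phi^{-\gamma}]$}
Put $t_0=T^2$ and $t_1=\phi^{-\gamma}$, and let $\nu$ be the law of $\ta_j$. We keep $\theta$ on $[1,t_0)$. From time $t_0$ on, let $\theta$ be the field of the LSW solution which starts from the law of $X(\ta_j,t_0)_+$.

\begin{lem}\label{ref2}
The triple $\sigma,\theta,\nu$ is a reference system on $[t_0,t_1]$.
\end{lem}

\begin{proof}
Property (R2) holds by construction. By independence, $W(a)=\E\,\mu((a-\zeta_j,\infty))$. Hence (\ref{data}) compares $W(a)$ with
\[
c_0\,\E(1-a+\zeta_j)_+^p=c_0\int_0^\infty py^{p-1}\,\PP(\zeta_j>y+a-1)\,dy ,
\]
and (R3) follows from (\ref{cramer}).

For the interval $I$ in (R4), the density bound in (\ref{data}) gives
\[
\nu(I)=\E\,\mu(I-\zeta_j)\prec\epsilon^{p'}\vs(t)^p\,\PP(\zeta_j>\inf I-1).
\]
Once (R1) is known, this is $O_\prec(\epsilon^{p'}/t)$. This is clear if $\sigma^pt\le1$. Otherwise it follows from (\ref{cramer}) and $\hat W(a_*)\asymp1/t$.

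To prove (R1), note that for $0<n\le1$ we have $\int X_+^nd\nu=\int_{a_*}^\infty W\,\pa_a(X^n)\,da$, where the weight $\pa_a(X^n)$ is decreasing. As long as $a_*\le1+K\sigma/4$, the part of $\int_{a_*}^\infty\hat W$ beyond $1+K\sigma/2$ is negligible. So for such $t\ge t_0$, (R3) shows that the moments with respect to $\nu$ are $M_n[1+o(1)]$. For $t<t_0$ the same argument applies to $\mu$, with $1-h$ in place of $1+K\sigma/2$. It gives ratios which are comparable to $1$, and tend to $1$ as $t\to\infty$ and $h\to0$. The masses of $\mu$ and $\nu$ at time $t_0$ differ by $O_\prec(\sigma T^C)=o(1)$.

Thus (R1) holds as long as $a_*\le1+K\sigma/4$. By Lemma \ref{apriori}(a), and since $\hat W(1+K\sigma/4)\le e^{-cK^2}$, this covers $t\le h^{-7}$.
\end{proof}

The labels $\ta_j$ are dependent, so we need the following form of Bernstein's inequality. Suppose that $F_j$ depends only on $\{a_i:|i-j|\le\ell\}$, and that $|F_j|\le h^{-C}$. Suppose also that, with overwhelming probability, the sum of $|F_j|$ over each cube of side $\ell$ is $O_\prec(b)$, where $b\ge h^C$. Then with overwhelming probability
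\begin{equation}\label{bern}
\Big|\sum_j(F_j-\E F_j)\Big|\prec b+\Big(b\sum_j\E|F_j|\Big)^{1/2}.
\end{equation}
To see this, group the sites into blocks of side comparable to $\ell$, and split the block sums into a bounded number of independent families. Truncate each block sum at $h^{-o(1)}b$, and apply the usual inequality to each family.

\begin{lem}\label{E2}
With overwhelming probability, the hypotheses of Proposition \ref{stab} hold on $[t_0,t_1]$ with $\epsilon=\epsilon'=h^{3/2}T^{-c_3}$ and $\rho=T^{-c_3/2}$. Here $c_3=\min\{c_2,2\alpha,1/4\}$, and $\eta>0$ is sufficiently small.
\end{lem}

\begin{proof}
We have $h^2t_1^{1/3}=\phi^{(1-\gamma)/3}$ and $\sigma^pt_1^{1/3}\asymp\phi^{p/4-\gamma/3}$. Also $t^{1/3}\vs(t)\le C\max\{1,\sigma t_1^{1/3}\}$ for $t\le t_1$. So by (\ref{gamma}) we may take $\delta$ so small that
\begin{equation}\label{small}
(h^2+\ell^2\sigma^p)\,t_1^{1/3}\le T^{-1},\qquad h^{1/2}t^{1/3}\vs(t)\le T^{-1}\quad\text{for }t\le t_1 .
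\end{equation}
This gives the second condition in (\ref{par}). The first holds for small $\eta$, because $\vs\ge\sigma$.

For $t_0\le s\le t_1$, let $\mathcal A'_s$ be the set of $j$ with $\ta_j\ge a_*(s)-2\rho^{1/4}\vs(s)$ or $a_j>a_*(s)$. A site belongs to it with probability $O_\prec(1/s)$. It is contained in the set $\{j:1-a_j\le CK\vs(s)\}$, whose sites are independent and have density $O_\prec(s^{-1}+\sigma^p)$. So the Chernoff bound and (\ref{small}) give, for cubes $Q$ of side $l\in[h,\ell]$,
\begin{equation}\label{count}
h^3\#(\mathcal A'_s\cap Q)\prec T^{-1}t_1^{-1/3}l+l^3/s .
\end{equation}
By (\ref{bern}) this extends to $l\ge\ell$, which proves (E1).

For $l=\ell$ the right side of (\ref{count}) is $O_\prec(T^{-1})$. We apply (\ref{bern}) to $F_j=h^31_{\ta_j>a}$ on a box, whose volume is comparable to $\rho^3t$. This bounds the left side of (E2) by $O_\prec(T^{-1/2}/\rho^3t)$. Since $\rho^4\ge T^{-1/2}$, (E2) follows.

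By (R2) we have $\E N=0$. So for (E3) it suffices to bound the deviation of $\mathcal S_t\tilde x(s)$ from its mean, for $s=t$ and $s=t_0$. Write $\tilde x_j(s)=X(a_j,s)_++f_j$. The first terms are independent, are $O_\prec(s)$, and are nonzero with probability $O(1/s)$. By (\ref{CS}) and Bernstein's inequality, they contribute
\[
O_\prec(h^{3/2}t^{2/3}+h^2t)=O_\prec(\epsilon\varpi),
\]
where we used $\vs(t)\le T^{-2\alpha}$ and (\ref{small}).

The terms $f_j$ are supported in $\mathcal A'_s$, and $|f_j|\prec\sigma s/\vs(s)$. By (\ref{count}) and $t\ge T^2$, the sum of $\Gamma_t\chi_j(z)$ over the sites of $\mathcal A'_s$ in any cube of side $\ell$ is
\[
O_\prec(T^{-1}t_1^{-1/3}+\ell^2/s)=O_\prec(T^{-2/3}t^{2/3}/s).
\]
The expected sum over all of $\mathcal A'_s$ is $O_\prec(t^{2/3}/s)$. So by (\ref{bern}) these terms contribute $O_\prec(T^{-1/3}\sigma t^{2/3}/\vs(s))=O_\prec(\epsilon\varpi)$. This proves (E3), since $\epsilon'=\epsilon$. The condition at time $t_0$ is in Lemma \ref{gauss}.
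\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{mech}]
The two applications of Proposition \ref{stab} show that the solution exists on $[1,\phi^{-\gamma}]$, and that $x_j\prec t$. The physical radii are therefore $O_\prec(h^3t^{1/3})=o(h)$, so no droplets touch. For some $c>0$ we have $|A_j(t)-a_j-\zeta_j|\le h^c\vs(t)$ throughout. This follows from (\ref{phase1}) for $t\le T^2$, and from (\ref{boot}) afterwards. Together with (\ref{Jb}) and Lemma \ref{gauss}, it proves Theorem \ref{mech}.

On each of the two intervals, (\ref{means}) and (R2) give $\langle R\rangle_t=[1+o(1)]/\theta(t)$. By (E2), (\ref{boot}) and (\ref{means}), the empirical distribution of $x_j(t)/t$ among the droplets present is within $o(1)$, in the L\'evy metric, of the law of $X(a,t)/t$ under $\nu$ conditioned on $a>a_*(t)$. Both errors are deterministic and uniform in $t$.

Now let $h\to0$ and $t\to\infty$ with $t\le\phi^{-\gamma}$, and recall that $\sigma^{-p}\asymp\phi^{-p/4}$. We apply Lemma \ref{compact} and Proposition \ref{rigid} to the reference system in use at time $t$, and use (R3). If $\phi^{p/4}t\to0$, the conditioned law and $t^{1/3}\theta(t)$ converge to those of the self-similar solution with $\kappa=2+3/p$. If $\phi^{p/4}t\to\infty$, they converge to those with $\kappa=2$. Since $w_\kappa$ is continuous, the distribution functions converge uniformly. This holds along every such sequence, so (\ref{first}) and (\ref{second}) follow.
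\end{proof}

\end{document}
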